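\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,tikz-cd}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\A}{\mathbf{A}}\renewcommand{\P}{\mathbf{P}}\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\fS}{\mathfrak{S}}\newcommand{\fM}{\mathfrak{M}}
\newcommand{\et}{{\mathrm{\acute{e}t}}}\newcommand{\an}{{\mathrm{an}}}\newcommand{\gd}{{\mathrm{good}}}
\newcommand{\one}{\mathbf{1}}
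\DeclareMathOperator{\Sm}{Sm}\DeclareMathOperator{\SH}{SH}\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator*{\colim}{colim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{De Rham representations are $p$-adic tame motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a number field or a $p$-adic field, we show that $p$-completed tame motivic cohomology is represented by an $E_\infty$-ring spectrum. We consider its modules that are built, modulo $p$, from varieties with potentially good reduction. Up to isogeny they carry a $t$-structure whose heart is the category of \emph{all} $p$-adic Galois representations that are de Rham at $p$. In particular, every representation that is geometric in the sense of Fontaine--Mazur comes from a $p$-adic limit of tame motives, and Bloch--Kato Selmer groups are groups of morphisms of tame motives.
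\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime, let $F$ be a number field or a finite extension of $\Q_p$, and put $O=\cO_F\otimes\Z_{(p)}$. In the tame topology of H\"ubner--Schmidt \cite{HS} on the category $\Sm_F$ of smooth separated $F$-schemes of finite type, an \'etale cover is allowed if every valuation over $O$ lifts to it with tame ramification. Over a perfect field of characteristic $p$ with resolution of singularities, Merici \cite{Mer} proved that tame motivic cohomology modulo $p^m$ is represented by a motivic ring spectrum, and he proposed to look for a tame form of syntomic cohomology in mixed characteristic. Tame Tate twists in mixed characteristic were considered by L\"uders \cite{Lud}.

Syntomic cohomology is meant to compute extensions of Galois representations that satisfy Fontaine's conditions. With rational coefficients, Nekov\'a\v r--Nizio\l\ \cite{NN} and D\'eglise--Nizio\l\ \cite{DN} built a ring spectrum with this property out of period rings. Its compact modules account for the de Rham representations generated by the cohomology of varieties.

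Here we show that the tame topology singles out the de Rham condition by itself, and that after $p$-completion every de Rham representation appears. Let $\Z/p^m(n)$ be the tame sheafification of the motivic complex. By Theorem \ref{thm:spectrum}, the complexes
\[
R\Gamma_t(X,\Z_p(n))=\varprojlim_m R\Gamma((X/O)_t,\Z/p^m(n))
\]
are represented by an $E_\infty$-ring $H\Z_p^t\in\SH(F)$. We call its $p$-complete modules \emph{$p$-adic tame motives}, and we write $h(X)$ for the cohomological motive of $X$. Let $\cM(F)$ be the category of $p$-adic tame motives $M$ such that $M/p$ lies in the thick subcategory generated by the $h(X)(n)/p$, where $n\in\Z$ and $X$ is smooth projective with potentially good reduction above $p$. (Good reduction means the existence of a smooth projective model.) Such an $M$ is dualizable and has an \'etale realization $\rho(M)$. Let $\cM(F)_\Q$ be the idempotent completion of the isogeny category. No period ring enters these definitions.

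\begin{thm}\label{thm:main}
Let $F$ be a number field or a finite extension of $\Q_p$.
\begin{enumerate}
\item The functor $\rho$ is conservative on $\cM(F)_\Q$, and there is a bounded $t$-structure on $\cM(F)_\Q$ for which $\rho$ is $t$-exact.
\item The functor $\rho$ is a tensor equivalence from the heart to the category of continuous finite-dimensional $\Q_p$-representations of $G_F$ that are de Rham at all places above $p$.
\item If $M$ lies in the heart and $V=\rho(M)$, then
\[
\Hom(\one,M[1])=H^1_g(F,V):=\ker\Bigl(H^1(F,V)\to\prod_{v\mid p}H^1(F_v,V\otimes B_{\mathrm{dR}})\Bigr).
\]
\end{enumerate}
\end{thm}

There is no restriction on $p$, on ramification or on Hodge--Tate weights. With the \'etale topology in place of the tame one, the same definitions produce all continuous representations. The existence part of Theorem \ref{thm:main} comes from an integral statement in which one elliptic curve suffices.

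\begin{thm}\label{thm:lattice}
Assume that $\mu_p\subset F$, and let $\cE$ be an elliptic curve over $F$ with good reduction above $p$ and an endomorphism $\Pi$ such that $\Pi^2=-p$. Let $L$ be a finite free $\Z_p$-module with a continuous action of $G_F$ that is trivial modulo $p$ and semistable above $p$. Then $L\simeq\rho(M)$ for a $p$-adic tame motive $M$ such that every $M/p^m$ is obtained from the $h(\cE^a)(n)/p$ by finitely many shifts, cones and retracts.
\end{thm}

Fontaine and Mazur \cite{FM} conjecture that an irreducible representation of the Galois group of a number field comes from a motive if it is almost everywhere unramified and de Rham at $p$. Theorem \ref{thm:main} gives the analogue for $p$-adic tame motives. It does not algebraize them, so it does not prove the conjecture. In the same way, Selmer classes come from tame motivic cohomology:

\begin{cor}\label{cor:selmer}
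Let $X$ be smooth projective over $F$ with potentially good reduction above $p$. Then $H^1_g(F,H^i_\et(X_{\overline F},\Q_p(n)))$ is a direct summand of $H^{i+1}_t(X,\Z_p(n))\otimes\Q$.
\end{cor}

The proof passes through a logarithmic variant of the prismatic $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Bha}. We prove integral purity for tame motivic cohomology (Proposition \ref{prop:purity}), and use it to embed tame motives of good reduction into gauges (Theorem \ref{thm:embedding}). The main step is that the powers of $\cE$ generate the category of gauges (Theorem \ref{thm:generation}).

Semistable lattices enter through the theorem of Du--Liu \cite{DL}, which extends that of Bhatt--Scholze \cite{BS2}, and we pass from crystals to gauges by the method of Guo--Li \cite{GL}. The description of gauges of geometric origin as modules over a syntomic spectrum rests on the duality theorem of Annala--Hoyois--Iwasa \cite{AHI2}. Over $\F_p$, this point of view appears in the work of Carmeli--Feng \cite{CF}.

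\subsection*{Future perspectives}
We do not prove that $\cM(F)$ is unchanged if all smooth projective varieties are allowed as generators. This would be a motivic form of semistable reduction. We also leave open whether $\cM(F)_\Q$ is the derived category of its heart when $F$ is local.

\section{Tame motivic cohomology in mixed characteristic}

Fix $m\ge1$, put $\mu(n)=\mu_{p^m}^{\otimes n}$, and let $\epsilon\colon X_\et\to(X/O)_t$ be the change of topology. The Beilinson--Lichtenbaum theorem \cite{Voe} gives
\[
\Z/p^m(n)=\tau_{\le n}R\epsilon_*\mu(n)\qquad(n\ge0),
\]
and we only use this description. These complexes form a graded $E_\infty$-algebra, with Chern classes given by the Kummer map $\G_m[-1]\to\Z/p^m(1)$.

A \emph{model} of $X\in\Sm_F$ is a schematically dense open immersion $j\colon X\to\cX$ into a separated $O$-scheme of finite type. A \emph{modification} is a proper map of models of $X$. Let $i\colon\cX_s\to\cX$ be the locus $p=0$, and set
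\[
\psi_\cX(n)=i^*Rj_*\mu(n),\qquad S_n(\cX)=R\Gamma_\et(\cX_s,\tau_{\le n}\psi_\cX(n)),\qquad \widetilde S_n(\cX)=\colim_{\cX'}S_n(\cX'),
\]
where $\cX'$ runs over the modifications of $\cX$. By proper base change, $R\Gamma(\cX_s,\psi_\cX(n))$ is invariant under modifications.

\begin{lemma}\label{lem:RZ}
For a proper model $\overline X$ of $X$ there is a natural multiplicative equivalence
\[
R\Gamma_t(X,\Z/p^m(n))\simeq R\Gamma_\et(X,\mu(n))\times_{R\Gamma(\overline X_s,\psi_{\overline X}(n))}\widetilde S_n(\overline X).
\]
If $F$ is local, the right side is $\widetilde S_n(\overline X)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4]{MRS}, tame cohomology can be computed after pullback to the tame site of the pair $(X,\overline X)$. On both sites our complex is the sheafification of $U\mapsto\tau_{\le n}R\Gamma_\et(U,\mu(n))$. Let $s$ be the projection from the second site to the limit of the \'etale sites of the modifications of $\overline X$. At a geometric point of this limit of characteristic $p$, the local pair is strictly henselian, and its tame covers are refined by finite Galois covers of order prime to $p$. Hence $i^*Rs_*$ is $t$-exact on $\Z/p^m$-sheaves; see \cite[Proposition 8.5]{Hub} and the proof of \cite[Theorem 7.2]{MRS}.

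It follows that $i^*Rs_*$ carries $\Z/p^m(n)\to R\epsilon_*\mu(n)$ to the colimit of the maps $\tau_{\le n}\psi(n)\to\psi(n)$. Away from $p=0$ all \'etale covers are tame, so the first map is an equivalence there. This gives the formula. The last assertion is proper base change over $O$.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $D$ be $\A^1_X$ or $\P^1_X$. Let $f\colon\cD\to\cX$ be a proper map from a model of $D$ to a model of $X$ which extends the projection and has fibres of dimension $\le1$. Assume that the zero section extends, and that $\cO(1)$ extends if $D=\P^1_X$. Then pullback and $c_1(\cO(1))$ give
\[
Rf_*\tau_{\le n}\psi_\cD(n)\simeq
\begin{cases}\tau_{\le n}\psi_\cX(n)&\text{if }D=\A^1_X,\\
\tau_{\le n}\psi_\cX(n)\oplus(\tau_{\le n-1}\psi_\cX(n-1))[-2]&\text{if }D=\P^1_X.\end{cases}
\]
\end{lemma}

\begin{proof}
Apply $Rf_*$ to $\tau_{\le n}\psi_\cD(n)\to\psi_\cD(n)\to\tau_{>n}\psi_\cD(n)$, and use the zero section to remove the summands coming from $\cX$. We get a fibre sequence $B'\to B\to B''$ with $B''$ in degrees $\ge n+1$. A proper scheme of dimension $\le1$ over a separably closed field of characteristic $p$ has $p$-cohomological dimension $\le1$, so $B'$ is in degrees $\le n+1$. Therefore $H^a(B')\to H^a(B)$ is injective for all $a$.

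For $\A^1_X$ we have $B=0$ by proper base change, so $B'=0$. For $\P^1_X$ we have $B=\psi_\cX(n-1)[-2]$. The Chern class lifts to $\tau_{\le1}\psi_\cD(1)$, so multiplication by it lifts $\tau_{\le n+1}B\to B$ to $B'$. By the injectivity above, this lift is an equivalence.
\end{proof}

By flattening \cite{RG}, every modification of $\P^1_\cX$ is dominated by one that satisfies the hypotheses of Lemma \ref{lem:curve} over a modification of $\cX$. Hence $S_*$, $\widetilde S_*$ and tame motivic cohomology all satisfy the \emph{$\P^1$-formula}
\begin{equation}\label{eq:P1}
(1,c_1)\colon R(n)(V)\oplus R(n-1)(V)[-2]\xrightarrow{\ \simeq\ }R(n)(\P^1_V)\qquad(n\ge1).
\end{equation}
In particular, a class on $\P^1_V$ that vanishes at $\infty$ vanishes on $\A^1_V$. This is what Gabber's effacement argument requires \cite{CHK}.

\begin{lemma}\label{lem:gabber}
Let $\Theta$ be one of the following:
\begin{enumerate}
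\item[(a)] a Nisnevich sheaf of complexes on $\Sm_F$;
\item[(b)] for $F$ local, a presheaf $\cX\mapsto R\Gamma_\et(\cX_s,\cC_\cX)$ on $\Sm_O$, where $\cC_\cX$ is compatible with \'etale pullback.
\end{enumerate}
Assume that for all $V$, every class on $\P^1_V$ vanishing at $\infty$ vanishes on $\A^1_V$. Then a class that vanishes on a dense open subset (of the special fibre, in case (b)) vanishes Zariski locally.
\end{lemma}

\begin{proof}
Lift the class to one supported on a nowhere dense closed subset $Z$. By the presentation lemma \cite[Theorem 3.1.1]{CHK}, \cite{HK}, there is locally an \'etale map to some $\A^1_V$ which embeds $Z$ as a closed subscheme finite over $V$, and such that $Z$ is the preimage of its image. In case (b) we apply this to the reduced special fibre and lift the coordinates. By excision the class comes from a class on $\P^1_V$ supported on $Z$. That class vanishes at $\infty$, hence on $\A^1_V$.
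\end{proof}

\begin{thm}\label{thm:spectrum}
The complexes $R\Gamma_t(-,\Z/p^m(n))$ are $\A^1$-invariant on $\Sm_F$. Their limits over $m$ are represented by an oriented $E_\infty$-ring $H\Z_p^t\in\SH(F)$.
\end{thm}

\begin{proof}
By \eqref{eq:P1} we may assume $n\ge1$. Let $\Theta(X)$ be the cone of pullback along $\A^1_X\to X$. The two untruncated terms in Lemma \ref{lem:RZ} are $\A^1$-invariant. So a class in $\Theta(X)$ is represented by a class in $S_n(\cD)$, where $\cD$ is a proper model of $\A^1_X$ mapping to a proper model $\overline X$ of $X$.

The map $\cD\to\overline X$ is flat of relative dimension one over a dense open $U\subset X$. After a blow-up of $\overline X$ outside $U$, Lemma \ref{lem:curve} applies to the strict transform, regarded as a model of $\A^1_U$. So the class vanishes on $U$. By Lemma \ref{lem:gabber} the Zariski cohomology sheaves of $\Theta$ vanish, and $\Theta=0$. The ring spectrum is obtained from \eqref{eq:P1} by the construction recalled in Section \ref{sec:modules}.
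\end{proof}

\begin{prop}[Purity]\label{prop:purity}
If $F$ is local and $\cX\in\Sm_O$ is regarded as a model of $\cX_F$, then $S_n(\cX)\to\widetilde S_n(\cX)$ is an equivalence.
\end{prop}

\begin{proof}
Again we may assume $n\ge1$. The cone is $R\Gamma(\cX_s,\cC_\cX)$, where $\cC_\cX$ is the cone of $\tau_{\le n}\psi_\cX(n)\to\colim_{g\colon\cX'\to\cX}Rg_*\tau_{\le n}\psi_{\cX'}(n)$. By flattening, a modification of an \'etale $\cX$-scheme is dominated by the pullback of a modification of $\cX$, so $\cC_\cX$ is compatible with \'etale pullback. At a generic point of $\cX_s$ the local ring of $\cX$ is a discrete valuation ring. All modifications are isomorphisms there, so $\cC_\cX$ vanishes at that point. Thus every class vanishes on a dense open subset of $\cX_s$, and Lemma \ref{lem:gabber} shows that all stalks of $\cC_\cX$ vanish.
\end{proof}

\begin{prop}\label{prop:locglob}
If $F$ is a number field and $X$ is smooth projective, then the following square is cartesian:
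\[
\begin{tikzcd}
R\Gamma_t(X,\Z_p(n))\ar[r]\ar[d]&\prod_{v\mid p}R\Gamma_t(X_{F_v},\Z_p(n))\ar[d]\\
R\Gamma_\et(X,\Z_p(n))\ar[r]&\prod_{v\mid p}R\Gamma_\et(X_{F_v},\Z_p(n)).
\end{tikzcd}
\]
\end{prop}

\begin{proof}
With $\Z/p^m$-coefficients, Lemma \ref{lem:RZ} identifies the vertical cones with colimits of $R\Gamma(\overline X_s,\tau_{>n}\psi_{\overline X}(n))$. We may take the colimits over the blow-ups of a fixed proper model in ideals containing a power of $p$. These ideals are the same before and after $p$-completing $O$. So are the complexes $\psi_{\overline X}(n)$, by the Fujiwara--Gabber theorem \cite[Corollary 6.6.4]{Fuj}.
\end{proof}

\section{Modules and the \'etale realization}\label{sec:modules}

Until we pass to isogeny categories, all stable $\infty$-categories of coefficients have $p$-complete mapping spectra, and tensor products are completed. For a set $S$ of objects, let $\langle S\rangle$ be the full subcategory of those $M$ such that $M/p$ lies in the thick subcategory generated by the $G/p$ with $G\in S$.

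\begin{lemma}\label{lem:complete}
Assume that the category containing $S$ has limits. An exact functor $\Phi$ on $\langle S\rangle$ that preserves the mapping spectra between objects of $S$ is an equivalence $\langle S\rangle\simeq\langle\Phi S\rangle$.
\end{lemma}

\begin{proof}
The functor identifies the thick subcategories generated by the $G/p$ and by the $\Phi G/p$. Since mapping spectra are $p$-complete, it is fully faithful. Given $N\in\langle\Phi S\rangle$, lift the tower $N/p^m$ to a tower $M_m$, and put $M=\varprojlim M_m$. The tower $(N/p^m)/p$ is pro-isomorphic to $N/p$, so $M/p$ is the object corresponding to $N/p$. Thus $M\in\langle S\rangle$, and the resulting map $\Phi M\to N$ is an equivalence modulo $p$.
\end{proof}

For a noetherian scheme $B$, let $\MS_B\supset\SH(B)$ be the category of $\P^1$-spectra of Nisnevich sheaves on $\Sm_B$ that send smooth blow-up squares to cartesian squares \cite{AHI2}. A graded $E_\infty$-algebra of such sheaves with a class satisfying \eqref{eq:P1} gives an $E_\infty$-ring in $\MS_B$. Its graded modules satisfying \eqref{eq:P1} give modules over this ring, and the construction is functorial and lax monoidal \cite[\S1]{AI}.

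Let $R$ be a $p$-complete $E_\infty$-ring in $\MS_B$. For $X$ smooth projective, the module $h(X)=\underline{\Hom}(\Sigma^\infty X_+,R)$ is dualizable by Atiyah duality \cite{AHI2}. Write $\langle R\rangle$ for $\langle h(X)(n)\rangle$, with $X$ smooth projective and $n\in\Z$. Its objects are dualizable, as one checks modulo $p$. If $R$ is oriented and $X$ has relative dimension $d$, the Thom isomorphism \cite{AHI1} gives $h(X)^\vee=h(X)(d)[2d]$, so
\begin{equation}\label{eq:maps}
\map(h(X),h(X')(n))=R(n+d)(X\times X')[2d].
\end{equation}
Negative weights are summands of nonnegative weights on products with copies of $\P^1$. By Lemma \ref{lem:complete}, a map $R\to R'$ of oriented rings that is an equivalence on smooth projective schemes in weights $\ge0$ therefore induces $\langle R\rangle\simeq\langle R'\rangle$.

\begin{lemma}\label{lem:psi}
Let $\cA$ be a $\Z_p$-linear presentably symmetric monoidal stable category with an invertible object $\one\{1\}$ whose powers form a graded $E_\infty$-algebra. Let $H\colon\Sm_B^{\mathrm{op}}\to\cA$ be a symmetric monoidal functor that sends Nisnevich squares and smooth blow-up squares to cartesian squares, and smooth projective schemes to dualizable objects. Assume that $H(\emptyset)=0$ and $H(\P^1)=\one\oplus\one\{-1\}[-2]$. Then
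\[
\Psi(\cF)(n)(X)=\map(\one,H(X)\otimes\cF\{n\})
\]
defines a lax monoidal functor $\Psi\colon\cA\to\MS_B$. It restricts to a monoidal equivalence $\langle H(X)\{n\}\rangle\simeq\langle\Psi(\one)\rangle$, where $X$ runs over smooth projective schemes.
\end{lemma}

\begin{proof}
We have $\Psi(H(X)\otimes\cF')=\underline{\Hom}(\Sigma^\infty X_+,\Psi\cF')$. Since $\Sigma^\infty X_+$ is dualizable for $X$ smooth projective, the map
\[
\Psi(\cF)\otimes_{\Psi(\one)}\Psi(\cF')\to\Psi(\cF\otimes\cF')
\]
is an equivalence for $\cF=H(X)$ and all $\cF'$. The case $X=\P^1$ gives the same for twists, so it holds for $\cF\in\langle H(X)\{n\}\rangle$. Taking $\cF'=\cF^\vee$ shows that $\Psi$ preserves the duals of the generators. For a generator $\cF$ we get
\[
\map(\Psi\cF,\Psi\cF')=\Psi(\cF^\vee\otimes\cF')(0)(B)=\map(\cF,\cF'),
\]
and we conclude by Lemma \ref{lem:complete}.
\end{proof}

Take for $\cA$ the $p$-complete derived category $D(F,\Z_p)$ of \'etale sheaves on $\Spec F$, and for $H$ the direct image of $\Z_p$. We get a functor $\Psi^\et$, and a ring $H\Z_p^\et=\Psi^\et(\one)$ under $H\Z_p^t$. The \emph{\'etale realization} is the monoidal functor
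\[
\rho\colon\langle H\Z_p^t\rangle\to\langle H\Z_p^\et\rangle\hookrightarrow D(F,\Z_p).
\]
The complex $\rho(M)$ is bounded, with cohomology finitely generated over $\Z_p$, since $\rho(M)/p$ has finite total cohomology. We define $\cM^\gd(F)\subset\cM(F)$ by allowing only varieties with good reduction above $p$.

\section{Tame motives and logarithmic gauges}

In this section and the next, $K$ is a finite extension of $\Q_p$ with residue field $k$ and uniformizer $\pi$. We put $W=W(k)$ and $\fS=W[[u]]$, and $E\in W[u]$ is the Eisenstein polynomial of $\pi$.

To a $\delta$-ring $A$ and an $A$-algebra $R$, Antieau--Krause--Nikolaus \cite[Theorem 1.2, \S\S6--7]{AKN} functorially attach prismatic complexes $\Delta_{R/A}\{n\}$ with a Hodge--Tate filtration $I^\bullet$. Their base changes $\Delta^{(1)}_{R/A}\{n\}$ along the Frobenius of $A$ carry a Nygaard filtration $\cN^\bullet$. There are multiplicative maps
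\[
\varphi\colon\cN^i\Delta^{(1)}_{R/A}\{n\}\to I^{i-n}\Delta_{R/A}\{n\},\qquad c\colon\Delta_{R/A}\{n\}\to\Delta^{(1)}_{R/A}\{n\},
\]
namely the relative Frobenius and the base change map. The syntomic complex $\Z_p(n)(R/A)$ is the fibre of $\mathrm{can}-c\varphi$ on $\cN^n\Delta^{(1)}_{R/A}\{n\}$. We use the following properties, in which cotangent complexes are $p$-completed.
\begin{enumerate}
\item[(P1)] If $A$ is perfect, this is the absolute theory of \cite{BL}. If $A$ completes to a prism $(A,I)$ with $IR=0$, it is the relative theory of \cite{BS1}. In particular the latter does not depend on the choice of $I$.
\item[(P2)] The complex $\Z_p(n)(R/A)$ is unchanged by Nygaard completion. Each $\gr^i_\cN\Delta^{(1)}_{R/A}\{n\}$ has a natural finite filtration by shifts of the $\wedge^jL_{R/A}$.
\item[(P3)] In the relative case with $I=(d)$, form the Rees module $\bigoplus_{i\in\Z}\cN^i\Delta^{(1)}_{R/A}\,t^{-i}$ and put $x=d/t$. Modulo $t$ it is $\bigoplus_{i\ge0}\Fil_i^{\mathrm{conj}}(\Delta_{R/A}/d)$, with $x$ acting by the transition maps. Modulo $(x,t)$ it is $\bigoplus_i\wedge^iL_{R/(A/d)}[-i]$. See \cite[\S15]{BS1} and \cite[\S5.1]{BL}.
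\end{enumerate}

Let $\Spec A^\bullet$ be the \v Cech nerve of $\A^1_W\to[\A^1/\G_m]_W$. Thus
\[
A^r=W[u,y_1^{\pm1},\dots,y_r^{\pm1}],
\]
with vertices $u\mapsto u$ and $u\mapsto uy_j$. The Frobenius raises the variables to the power $p$, and $A^r\to\cO_K$ sends $u$ to $\pi$ and $y_j$ to $1$. Each vertex gives a prism structure on the completion of $A^r$, generated by the image of $E$. Write $\Delta_r$, $\Delta_r^{(1)}$ and $\cR_r$ for the prismatic cohomology of $\cO_K/A^r$, its Frobenius twist and its Rees algebra. The element $x=E(u)/t$ has degree $1$, and $t$ has degree $-1$. We have
\[
\Delta_0=\Delta_0^{(1)}=\fS,\qquad c=\varphi_\fS,\qquad\cR_0=\fS[x,t]/(xt-E).
\]
The ring $\cR_0$ is regular. The prisms $\Delta_r=A^r\{(y_j-1)/E\}^\wedge$ are the self-products of the Breuil--Kisin prism in the logarithmic prismatic site of $\cO_K$ \cite[\S5]{DL}.

\begin{lemma}\label{lem:rings}
\begin{enumerate}
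\item $\cR_r/t$ is free over $\cO_K[x]$, and $\cR_r/(x,t)$ is the divided power algebra over $\cO_K$ on the elements $X_j=(y_j-1)/t$.
\item Along every vertex, $\cR_r$ is flat over $\cR_0$, and $\Delta_r$ and $\Delta_r^{(1)}$ are flat over $\fS$.
\item The ideals $(p,u)$ and $J=(p,u,x,t)$ do not depend on the vertex. The cosimplicial ring $\cR_\bullet/J$ is the cobar construction of the divided power Hopf algebra $\Gamma_k[X]$, with $X$ primitive of degree $1$. The ring $\Delta_\bullet/(p,u)$ is that of a Hopf algebra with an exhaustive increasing filtration whose associated graded is $\Gamma_k[X]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $L_{\cO_K/(A^r/E)}[-1]$ is free on the $y_j-1$, so (1) follows from (P3). For the same reason $\Delta_r/E$ is the completion of a free $\cO_K$-module. Hence $\Delta_r$ and its Frobenius twist are $(p,u)$-completely flat over $\fS$. So $\cR_r$ is completely flat over $\cR_0$, as this holds both modulo $t$ and after inverting $t$. Since $\cR_0$ is noetherian and $\cR_r$ is complete in each degree, the Artin--Rees lemma gives (2).

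For (3), the $y_j$ are units and $(E(uy_j)-E(u))/t\in uX_j\cR_r$. Reduction modulo $u$ gives the cohomology of $k$ relative to $A^\bullet/u$. There the prism structure $(p)$ is compatible with all cosimplicial maps, and (P3) gives the remaining assertions.
\end{proof}

Let $N$ be a complex of graded $\cR_r$-modules which is $(p,u)$-complete in each degree $[N]_i$. Let $N^-$ be the completion of $[N[1/t]]_0$, a $\Delta_r^{(1)}$-module. Let $N^+$ be the degree zero part of the completed base change of $N$ along $\varphi\colon\cR_r\to\bigoplus_iI^i\Delta_r$, a $\Delta_r$-module. The conjugate filtration is exhaustive, so $N^+$ is the completion of $[N[1/x]]_0$.

A \emph{gauge of level $r$} is such an $N$ with an equivalence $c^*N^+\simeq N^-$. The category $\cG$ of \emph{logarithmic gauges} is the limit of these categories over the cosimplicial diagram. For $\cF=(N_r)_r\in\cG$ we call $N=N_0$ the \emph{chart} of $\cF$. The unit is denoted $\cO$, the Breuil--Kisin twists give invertible objects $\cO\{n\}$, and
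\begin{equation}\label{eq:RGamma}
R\Gamma(\cF):=\map(\cO,\cF)=\Tot\fib\bigl(\mathrm{can}-c\varphi\colon[N_\bullet]_0\to N_\bullet^-\bigr).
\end{equation}
We call $\cF$ \emph{perfect} if its chart is a perfect complex; it is then dualizable. By regularity of $\cR_0$ and Lemma \ref{lem:rings}(2), perfect gauges have a bounded $t$-structure. Its heart consists of the \emph{coherent} gauges, whose chart is a finitely generated module.

\begin{lemma}\label{lem:H}
For $\cX\in\Sm_{\cO_K}$, the Rees modules of $\Delta^{(1)}_{\cX/A^\bullet}$ form an object $H(\cX)\in\cG$, which is perfect if $\cX$ is proper. The functor $H$ satisfies the hypotheses of Lemma \ref{lem:psi}.
\end{lemma}

\begin{proof}
By (P3), each Rees module is a gauge of level $r$ with $N^+=\Delta_{\cX/A^r}$. Consider a gauge $N$ of level $r$ such that $N/t$ vanishes in very negative degrees. If $N/(x,t)=0$, then $N/t=0$ by induction on the degree. Then $N^+/E=0$, so $N^+=0$ and $N^-=0$, and finally $N=0$.

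We may therefore check the cartesian property, the K\"unneth formula and the excision properties modulo $(x,t)$. There the Rees module is the Hodge cohomology of the completion $\widehat\cX$ tensored with $\cR_r/(x,t)$, and the assertions are standard. The same applies to the formula for $H(\P^1)$, with the syntomic Chern class.

If $\cX$ is proper, each $\cN^i\Delta^{(1)}_{\cX/A^0}$ is perfect over $\fS$. The map $t\colon\cN^{i+1}\to\cN^i$ is an equivalence for $i<0$. The cone of $x\colon\cN^i\to\cN^{i+1}$ is the step $i+1$ of the Hodge filtration \cite[\S5.2]{BL}, which vanishes for $i\gg0$. So the chart has bounded finitely generated cohomology.
\end{proof}

Choose compatible $p$-power roots $\pi^\flat$ of $\pi$. The Galois translates of $[\pi^\flat]$ define a map of cosimplicial $\delta$-rings $A^\bullet\to\mathrm{Cont}(G_K^\bullet,A_{\inf})$. Base change along it gives, for $\cF$ perfect with chart $N$, an object
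\[
T(\cF)=\bigl(N^+\otimes_\fS W(\C_p^\flat)\bigr)^{\varphi=1}\in D(K,\Z_p).
\]
The functor $T$ is monoidal and $t$-exact, $T(\cO\{1\})=\Z_p(1)$, and $T(\cF)\otimes W(\C_p^\flat)=N^+\otimes W(\C_p^\flat)$. The \'etale comparison theorem \cite[Theorem 9.1]{BS1}, applied after the same base change, gives natural lax monoidal maps to the cohomology of the rigid generic fibre:
\begin{equation}\label{eq:gamma}
R\Gamma(H(\cX)\otimes\cF)\to R\Gamma_\et(\widehat\cX_\eta,T(\cF)).
\end{equation}
They extend the comparison maps of \cite[\S8.3]{BL}. For $\cX$ proper the same theorem gives $T(H(\cX))=R\Gamma_\et(\cX_{\overline K},\Z_p)$.

\begin{prop}\label{prop:semistable}
Every lattice in a semistable representation of $G_K$ is $T(\cF)$ for a coherent gauge $\cF$. The functor $T$ is an equivalence from coherent gauges up to isogeny to semistable representations.
\end{prop}

\begin{proof}
A logarithmic $F$-crystal is a cartesian system $\fM_\bullet$ of finite free $\Delta_\bullet$-modules with compatible isomorphisms $\varphi^*\fM_r[1/I]\simeq\fM_r[1/I]$. By \cite[\S5]{DL}, \'etale realization identifies these with semistable lattices. Following \cite{GL}, put
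\[
\Fil_r^i=\{m\in c^*\fM_r:\varphi(m)\in I^i\fM_r\},\qquad N_r=\bigoplus_i\Fil_r^i\,t^{-i}.
\]
We have $\Fil^i_0=\varphi^*\fM_0$ for $i\ll0$ and $\Fil^i_0=E^i\fM_0$ for $i\gg0$. So $N_0$ is finitely generated, $N_0^+=\fM_0$ and $N_0^-=\varphi^*\fM_0$. By construction $N_0/t$ has no $x$-torsion.

We claim that $N_0\otimes_{\cR_0}\cR_r=N_r$ along every vertex. By flatness, the left side is the Rees module of a filtration $\Fil'\subset\Fil_r$ of $c^*\fM_r$, and both filtrations are everything for $i\ll0$. It suffices to see that $\varphi\colon\gr^i_{\Fil'}\to I^i\fM_r/I^{i+1}\fM_r$ is injective. By flatness again, $\gr^i_{\Fil'}$ embeds in $[(N_0/t)[1/x]\otimes\cR_r]_i$. This is a free $\cO_K$-module by Lemma \ref{lem:rings}(1), so it embeds in its completion $I^i\fM_r/I^{i+1}\fM_r$. The claim follows. We obtain a fully faithful functor $\fM\mapsto\cF(\fM)$ to coherent gauges, compatible with realizations.

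It remains to show that every coherent $\cF$ is isogenous to some $\cF(\fM)$. Its chart gives a Breuil--Kisin module $N^+$, so $N^+[1/p]$ is free \cite[Proposition 4.3]{BMS1}. The double dual of $N^+$ is free, and by flatness it extends to a logarithmic $F$-crystal $\fM$. The maps $[N_r]_i\to c^*\fM_r$ land in $\Fil^i_r$ and define $\cF\to\cF(\fM)$. Its kernel and cokernel have charts $N'$ with $N'^+[1/p]=0$, hence also $N'^-[1/p]=0$. So $N'[1/p]$ is killed by a power of $(x,t)$.

Let $U\subset N'[1/p]$ be the kernel of $t$. Its two pullbacks to $\cR_1[1/p]/t=K[x,X_1]$ are isomorphic. The second vertex sends $x$ to
\[
x'=x+\pi E'(\pi)X_1,
\]
so this ring is $K[x,x']$. Now $x$ is nilpotent on the first pullback and injective on the second. Hence $U=0$, and therefore $N'[1/p]=0$.
\end{proof}

Put $\Lambda(n)(\cX)=R\Gamma(H(\cX)\{n\})=\Tot\Z_p(n)(\cX/A^\bullet)$. The proof below uses a residue sequence of the kind established for logarithmic syntomic cohomology in \cite{BLMP}.

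\begin{prop}\label{prop:nearby}
For $\cX\in\Sm_{\cO_K}$, the map \eqref{eq:gamma} induces multiplicative equivalences $\Lambda(n)(\cX)/p^m\simeq S_n(\cX)$.
\end{prop}

\begin{proof}
Let $Y=\cX_k$ and $B^\bullet=A^\bullet/u$. We first show that
\begin{equation}\label{eq:square}
\begin{tikzcd}
\Z_p(n)(\cX/W)\ar[r]\ar[d]&\Tot\Z_p(n)(\cX/A^\bullet)\ar[d]\\
\Z_p(n)(Y/W)\ar[r]&\Tot\Z_p(n)(Y/B^\bullet)
\end{tikzcd}
\end{equation}
is cartesian. By (P2) we may replace $\Z_p(n)$ by $\wedge^iL$. The cotangent complex of $A^r$ over $[\A^1/\G_m]$ is free on the $r+1$ vertices, so its pullback to $\cX$ is a contractible cosimplicial module. The right column thus becomes $\wedge^iL_{\cX/[\A^1/\G_m]}\to\wedge^iL_{Y/B\G_m}$.

Filter all four terms using $\cX\to\Spec W[u]$ and $Y\to\Spec W$. There are two graded pieces. In one the horizontal maps are identities. The other is the tensor product of $\wedge^{i-1}L_{\cX/W[u]}$ with the square expressing the exactness of
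\[
0\to\cO_\cX\,du\to\cO_\cX\,du/u\to\cO_Y\to0.
\]
So \eqref{eq:square} is cartesian.

The rank one unit $y_1\in1+I\Delta_1$ has a prismatic logarithm, which is fixed by Frobenius and additive in the unit \cite[\S\S2.5--2.7]{BL}. Hence $c(\log_\Delta y_1)$ is a cocycle and defines $\ell\in H^1(\Lambda(1)(\cO_K))$. Under the base change defining $T$, the unit $y_1$ becomes $g\mapsto[g\pi^\flat/\pi^\flat]$. So the \'etale image of $\ell$ is the Kummer class of $\pi$. Modulo $u$ the cocycle is $\log y_1$, which is $y_1-1$ modulo $\cN^2$.

By (P3), the totalized Rees module of $Y/B^\bullet$ modulo $(x,t)$ is the Hodge cohomology of $Y$ tensored with the cobar cohomology $k\oplus kX[-1]$ of $\Gamma_k[X]$. So $1$ and $\ell$ form a basis of it over the Hodge cohomology of $Y$. By induction on the degree they are also a basis on Nygaard graded pieces. Then (P2) identifies the lower right term of \eqref{eq:square} with $\Z_p(n)(Y)\oplus\ell\cdot\Z_p(n-1)(Y)[-1]$. We obtain a fibre sequence
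\begin{equation}\label{eq:residue}
\Z_p(n)(\widehat\cX)\to\Lambda(n)(\cX)\to\Z_p(n-1)(Y)[-1],
\end{equation}
whose second map sends $\ell\cdot a$ to $a|_Y$.

Reduce modulo $p$ and regard the terms as \'etale sheaves on $Y$. The third is $\Omega^{n-1}_{Y,\log}[-n]$ by \cite[\S8]{BMS2}. By \cite[Theorem 1.8 and Example 1.9]{BM}, the first is Sato's complex \cite{Sat}, that is, the fibre of the tame symbol $\tau_{\le n}\psi_\cX(n)\to\Omega^{n-1}_{Y,\log}[-n]$. So $\Lambda(n)/p$ lies in degrees $\le n$, and \eqref{eq:residue} maps to Sato's fibre sequence. The tame symbol of $\{\pi,a_1,\dots,a_{n-1}\}$ is $d\log\bar a_1\wedge\dots\wedge d\log\bar a_{n-1}$ up to sign, so the map on third terms is $\pm1$. Hence $\Lambda(n)/p=\tau_{\le n}\psi_\cX(n)$ for $m=1$.

By induction, $\Lambda(n)/p^m$ lies in degrees $\le n$, and the cone of its map to $\psi_\cX(n)$ lies in degrees $>n$. This proves the assertion for all $m$. It is multiplicative because the truncations $\tau_{\le n}$ in weight $n$ form a lax monoidal coreflection.
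\end{proof}

\begin{thm}\label{thm:embedding}
There is a fully faithful monoidal functor $\Phi$ from $\cM^\gd(K)$ to perfect gauges such that $\Phi(h(\cX_K)(n))=H(\cX)\{n\}$ for $\cX$ smooth projective over $\cO_K$, and $T\circ\Phi\simeq\rho$.
\end{thm}

\begin{proof}
Let $j\colon\Spec K\to\Spec\cO_K$. Lemmas \ref{lem:psi} and \ref{lem:H} give a functor $\Psi\colon\cG\to\MS_{\cO_K}$ with $\Psi(\cO)=\Lambda$. For a Galois complex $V$, let $\Psi^\an(V)$ represent $\cX\mapsto R\Gamma_\et(\widehat\cX_\eta,V(*))$, and put $\Lambda^\an=\Psi^\an(\Z_p)$. Lemma \ref{lem:RZ} and Propositions \ref{prop:purity} and \ref{prop:nearby} give natural multiplicative maps
\[
R\Gamma_t(\cX_K,\Z/p^m(n))\to\widetilde S_n(\cX)\simeq S_n(\cX)\simeq\Lambda(n)(\cX)/p^m.
\]
These give a commutative square of oriented rings
\[
\begin{tikzcd}
j_*H\Z_p^t\ar[r]\ar[d]&\Lambda\ar[d]\\
j_*H\Z_p^\et\ar[r]&\Lambda^\an,
\end{tikzcd}
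\]
whose horizontal maps are equivalences on smooth projective schemes. By \eqref{eq:maps} and Lemmas \ref{lem:complete} and \ref{lem:psi},
\[
\cM^\gd(K)\simeq\langle j_*H\Z_p^t\rangle\simeq\langle\Lambda\rangle\simeq\langle H(\cX)\{n\}\rangle\subset\cG.
\]
This defines $\Phi$. A gauge $\cF$ in its image is perfect, because its chart is complete and perfect modulo $p$.

By \eqref{eq:gamma} there are natural maps $\Psi(\cF)\to\Psi^\an(T\cF)\leftarrow j_*\Psi^\et(T\cF)$. Each exhibits the middle term as an extension of scalars to $\Lambda^\an$, and the right term lies in $\langle j_*H\Z_p^\et\rangle$. Indeed, these assertions hold for $\cF=H(\cX)\{n\}$ and can be checked modulo $p$. Since $\langle j_*H\Z_p^\et\rangle\simeq\langle\Lambda^\an\rangle$, we get $T\circ\Phi\simeq\rho$.
\end{proof}

\section{Generation by one elliptic curve}

We call a gauge \emph{torsion} if the cohomology of its chart is killed by a power of $(p,u)$. No completions are needed for such gauges. Let $\Gamma_J$ denote derived $J$-power torsion. The next lemma is modelled on the description of sheaves on the Hodge--Tate locus in \cite[\S3.5]{BL}.

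\begin{lemma}\label{lem:unipotent}
\begin{enumerate}
\item Every perfect torsion gauge is compact in $\cG$.
\item Let $\cF$ be a torsion gauge with chart $N$, such that $R\Gamma(\cF\{n\})=0$ for all $n$. If $\Gamma_JN=N$ or $\Gamma_JN=0$, then $\cF=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cF$ be torsion. Since $xt=E$ lies in $(p,u)$, there are fibre sequences $\Gamma_JN_r\to N_r\to N_r[1/x]\times N_r[1/t]$. In degree zero the last term is $N_r^+\times N_r^-$. The map in \eqref{eq:RGamma} factors through it and is the identity on $N_r^-$. We get a fibre sequence
\begin{equation}\label{eq:cousin}
\Tot\,[\Gamma_JN_\bullet]_0\to R\Gamma(\cF)\to\Tot N_\bullet^+.
\end{equation}

By Lemma \ref{lem:rings}, the cohomology modules of $\Gamma_JN_\bullet$ and of $N_\bullet^+$ are cartesian. They have exhaustive increasing filtrations whose quotients are killed by $J$, respectively by $(p,u)$. These quotients are comodules over the two Hopf algebras of Lemma \ref{lem:rings}(3). Both Hopf algebras are connected as coalgebras, so every comodule is a union of iterated extensions of trivial ones. The cobar cohomology of $k$ vanishes in degrees $\ge2$ for $\Gamma_k[X]$, hence also for the filtered Hopf algebra.

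It follows that the spectral sequences of the two totalizations in \eqref{eq:cousin} are concentrated in the columns $0$ and $1$. So they converge, also for unbounded complexes, and the totalizations commute with direct sums. If $\cC$ is perfect and torsion, the gauges $\cC^\vee\otimes\cF'$ are torsion with a bound independent of $\cF'\in\cG$. This proves (1).

For (2), suppose that $\Gamma_JN=N\ne0$. Some cohomology module contains a trivial one-dimensional comodule, and a twist $\{n\}$ moves it to degree zero. This gives a nonzero class in column $0$, so $R\Gamma(\cF\{n\})\ne0$. If $\Gamma_JN=0$, the same argument applied to $\Tot N_\bullet^+$ gives $N^+=0$. Then $N^-=c^*N^+=0$, and so $N=0$.
\end{proof}

From now on assume that $\mu_p\subset K$. The syntomic Chern class of a primitive $p$-th root of unity is a map $\beta\colon\cO/p\to\cO\{1\}/p$ for which $T(\beta)$ is invertible. Let $Q$ be its cone.

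\begin{lemma}\label{lem:bott}
\begin{enumerate}
\item The gauge $Q$ is perfect and torsion, and $Q\otimes-$ is conservative on $\cG$.
\item For $\cF$ perfect, $T$ induces $\colim_nR\Gamma(\cF\{n\}/p)\simeq R\Gamma(G_K,T(\cF)/p)$, where the colimit is taken along $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the chart, $\beta$ is multiplication by $f(u)x$ with $f\in k[[u]]$. We have $f\ne0$ because $T(\beta)\ne0$. We have $f(0)=0$ because the root of unity reduces to $1$ in $k$. As $xt$ is a power of $u$ modulo $p$, inverting $\beta$ is the same as inverting $u$. This gives (1), since charts are $(p,u)$-complete.

The complexes in \eqref{eq:RGamma} are uniformly bounded below, so the colimit in (2) is the totalization of the Frobenius fixed points of $(N_\bullet^-/p)[1/u]$. The maps $c$ and $\varphi$ identify these with the fixed points of $(N_\bullet^+/p)[1/u]$. Frobenius fixed points are unchanged by completed perfection, and they compute the cohomology of the associated local system \cite[\S3]{BS2}. The completed perfection of $(\Delta_\bullet/p)[1/u]$ represents the \v Cech nerve of $\Spd K(\pi^{1/p^\infty})^\wedge\to\Spd K$. So (2) follows by descent.
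\end{proof}

\begin{thm}\label{thm:generation}
Let $\cE$ be an elliptic curve over $\cO_K$ with an endomorphism $\Pi$ such that $\Pi^2=-p$. Then the gauges $Q\otimes H(\cE^a)\{n\}$, for $a\ge0$ and $n\in\Z$, are compact generators of $\cG$. In particular, the thick subcategory they generate contains every perfect torsion gauge.
\end{thm}

\begin{proof}
Let $\cC$ be the thick subcategory generated by the $H(\cE^a)\{n\}$. We first construct an object of $\cC$ supported exactly on $V(J)$.

Modulo $(x,t)$, the chart of $H(\cE)$ is the Hodge cohomology of $\cE$. So $H(\cE)$ is an iterated extension of $\cO$, $\cH[-1]$ and $\cO\{-1\}[-2]$, where the chart of $\cH$ is free on two generators, of degrees $0$ and $1$. The cup product gives $\cH^\vee\simeq\cH\{1\}$, by Serre duality modulo $(x,t)$. Hence $\cH\in\cC$, and $\cC$ is closed under tensor products and duals.

For degree reasons, $\Pi$ acts on the chart of $\cH$ by a matrix
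\[
\begin{pmatrix}\alpha&b\,x\\b'\,t&\alpha'\end{pmatrix},\qquad\alpha,\alpha',b,b'\in\fS.
\]
From $\Pi^2=-p$ we get $\alpha^2+bb'E=-p$ and $(\alpha+\alpha')b=0$. Thus $\alpha\in(p,u)$. Since $p\notin(p,u)^2$, the elements $b$ and $b'$ are units, and $\alpha'=-\alpha$. The entries therefore generate the ideal $(\alpha,x,t)\subset J$. It contains $E$ and $p$, so its radical is $J$.

Let $\mathfrak s$ be the kernel of the surjective trace map $\cH^\vee\otimes\cH\to\cO$. It has rank $3$ and trivial determinant, and $\Pi$ is a section of it. The Koszul complex of this section is
\[
\cK=\bigl[\cO\to\mathfrak s\to\wedge^2\mathfrak s\to\wedge^3\mathfrak s\bigr].
\]
Its terms $\cO$, $\mathfrak s$, $\mathfrak s^\vee$ and $\cO$ lie in $\cC$, so $\cK\in\cC$. Its chart is the Koszul complex on $\alpha,x,t$.

The proposed generators are compact by Lemma \ref{lem:unipotent}(1). Let $\cF$ be right orthogonal to them, and put $\cF'=\cF\otimes Q$, with chart $N'$. The gauge $Q$ is self-dual up to shift and twist, so $R\Gamma(\cF'\otimes G)=0$ for all $G\in\cC$. The chart of $\cF'\otimes\cK$ is $J$-power torsion, so $\cF'\otimes\cK=0$ by Lemma \ref{lem:unipotent}(2). As $J$ is the radical of $(\alpha,x,t)$, this means that $\Gamma_JN'=0$. A second application of Lemma \ref{lem:unipotent}(2) gives $\cF'=0$, and Lemma \ref{lem:bott}(1) gives $\cF=0$. The last assertion follows because perfect torsion gauges are compact.
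\end{proof}

\section{Proof of the main theorems}

We return to the field $F$ of the introduction. If $F$ is local, its only place above $p$ has $F_v=F$. Let $\cG(F)$ be the category whose objects consist of $V\in D(F,\Z_p)$, a perfect gauge $\cF_v$ over $F_v$ for each $v\mid p$, and equivalences $V|_{F_v}\simeq T(\cF_v)$. By Theorem \ref{thm:embedding} there is a monoidal functor
\[
\Phi_F\colon\cM^\gd(F)\to\cG(F),\qquad M\mapsto\bigl(\rho(M),(\Phi(M_{F_v}))_v\bigr).
\]
It is fully faithful by \eqref{eq:maps}, Proposition \ref{prop:locglob} and Lemma \ref{lem:complete}.

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
By Proposition \ref{prop:semistable}, $L$ extends to an object $\mathbf F=(L,(\cF_v)_v)$ of $\cG(F)$. Let $\cD$ be the thick subcategory generated by the $\Phi_F(h(\cE^a)(n))/p$. By Lemma \ref{lem:complete} it suffices to show that $\mathbf F/p\in\cD$.

Choose a primitive $p$-th root of unity in $F$. It defines $\beta$ and its cone $Q$ in $\cG(F)$. Choose a basis of $L/p$; its $d$ elements are Galois invariant. By Lemma \ref{lem:bott}(2), for $n\gg0$ their products with $\beta^n$ lift to $H^0R\Gamma(\cF_v\{n\}/p)$ at every $v$. We get a map
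\[
(\one\{-n\}/p)^{\oplus d}\to\mathbf F/p
\]
which is an equivalence on Galois components. Its cone is therefore a direct sum of perfect gauges $\cC_v$, each placed at one $v$, with $T(\cC_v)=0$. Each $\cC_v$ is killed by a power of $p$, and its chart vanishes after inverting $u$. So it is torsion.

By Theorem \ref{thm:generation}, $\cC_v$ lies in the thick subcategory generated by the $v$-components of the objects $Q\otimes\Phi_F(h(\cE^a)(n'))\in\cD$. These objects have zero Galois component, so their $v$-components are direct summands of them. Hence $\cC_v\in\cD$, and $\mathbf F/p\in\cD$.
\end{proof}

\begin{prop}\label{prop:homs}
Let $M\in\cM(F)_\Q$ and $V^i=H^i(\rho(M))$.
\begin{enumerate}
\item Each $V^i$ is de Rham at all places above $p$.
\item If $V^i=0$ for $i<0$, then $\Hom(\one,M[i])=0$ for $i<0$, and $\Hom(\one,M)=H^0(F,V^0)$.
\item If $V^i=0$ for $i\ne0$, then $\Hom(\one,M[1])=H^1_g(F,V^0)$.
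\end{enumerate}
\end{prop}

\begin{proof}
The reduction modulo $p$ of an object of $\cM(F)$ involves finitely many varieties. So $M_{F'}\in\cM^\gd(F')_\Q$ for some finite Galois extension $F'/F$, with group $G$. By \eqref{eq:maps}, maps of degree zero between motives of finite \'etale $F$-schemes are the maps of the corresponding permutation modules. Hence $\one$ is the summand of $h(\Spec F')$ cut out by averaging over $G$, and
\[
\Hom(\one,M[i])=\Hom(\one,M_{F'}[i])^G.
\]
The groups $H^0$ and $H^1_g$ satisfy the same descent. We may thus assume that $M\in\cM^\gd(F)_\Q$.

Suppose first that $F$ is local. By Theorem \ref{thm:embedding} we can compute in perfect gauges up to isogeny. By Proposition \ref{prop:semistable}, this category has a bounded $t$-structure whose heart is identified by the $t$-exact functor $T$ with semistable representations. This gives (1) and (2). In (3) it identifies $\Hom(\one,M[1])$ with the group of semistable extensions of $\Q_p$ by $V^0$. This group is $H^1_g(F,V^0)$, since a de Rham extension of semistable representations is semistable \cite[\S6]{Ber}.

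If $F$ is a number field, (1) follows from the local case. Since $\Phi_F$ is fully faithful,
\[
\map(\one,M)=R\Gamma(G_F,\rho M)\times_{\prod_vR\Gamma(G_{F_v},\rho M)}\prod_v\map(\one,M_{F_v}).
\]
The Mayer--Vietoris sequence and the local case give (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V$ be de Rham above $p$. It is potentially semistable there \cite{Ber}. An elliptic curve with complex multiplication by $\Z[\sqrt{-p}]$ is defined over a number field and has potentially good reduction. So a stable lattice $L\subset V$ satisfies the hypotheses of Theorem \ref{thm:lattice} over a finite extension $f\colon\Spec F'\to\Spec F$. Let $M'$ be the resulting motive. Then $f_*M'$ lies in $\cM(F)$, and its realization is the representation induced from $L|_{F'}$. Rationally, this contains $V$ as a direct summand.

Consider the objects of $\cM(F)_\Q$ whose realization lies in degree zero. Proposition \ref{prop:homs}(2), applied to $M_1^\vee\otimes M_2$, shows that $\rho$ is fully faithful on them. So the projector onto $V$ lifts to $f_*M'$ and defines an object $M_V$ with $\rho(M_V)=V$. The same statement applied to $M^\vee\otimes M$ shows that $\rho$ is conservative.

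Define $\cM^{\le0}$ and $\cM^{\ge0}$ by the corresponding conditions on $\rho(M)$. By Proposition \ref{prop:homs}(2) there are no nonzero maps from $\cM^{\le0}$ to $\cM^{\ge1}$. Let $M\ne0$, and let $V=H^a(\rho M)$ be the lowest nonzero cohomology. It is de Rham above $p$. By Proposition \ref{prop:homs}(2), the map $V[-a]\to\rho M$ lifts to $M_V[-a]\to M$, and the cone lies in $\cM^{\ge a+1}$. Induction on the number of nonzero cohomology groups now gives the truncation triangles. This proves (1) and (2), and (3) is Proposition \ref{prop:homs}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:selmer}]
We may assume that $X$ is connected. An ample class gives a map $h(X)\to h(X)(1)[2]$. It satisfies hard Lefschetz on cohomology objects, because $\rho$ is $t$-exact and conservative. By Deligne's criterion \cite{Del}, $h(X)$ is the direct sum of its shifted cohomology objects in $\cM(F)_\Q$. Apply $\Hom(\one,-(n)[i+1])$ and Theorem \ref{thm:main}(3).
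\end{proof}

\end{document}
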